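# Resurgence and Borel summability of WKB series in arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a linear differential system of any rank, with a small parameter $\hbar$, on a compact Riemann surface. We assume that the spectral curve is smooth and connected and that the poles are non-degenerate. We prove that the WKB solutions and Voros symbols are resurgent, and Borel summable in almost every direction. We also obtain convergent Stokes and connection formulas.

## 1. Introduction

### Previous results

For second-order equations, Borel summability of WKB solutions is due to Koike–Schäfke (unpublished), Nemes [Ne1] and Nikolaev [Ni1]. Nikolaev [Ni2] proved resurgence for Schrödinger equations with simple turning points on any compact curve, as conjectured by Voros and Écalle. His summability theorem excludes the phases of divergent trajectories.

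From order three on, Stokes curves cross and create new ones [BeNR, GMN], and the resulting network can be dense [KT]. The exact steepest descent method [AKT] treats coefficients of low degree. The strongest summability theorem I know is that of Nemes [Ne2]. It concerns the characteristic equation $y^n=f(x)$, on domains where new Stokes curves play no role.

Summability in higher order is posed as an open problem by Hollands and Neitzke [HN, §1.8], and was still described as expected in October 2026 [KT]. Endless continuability is conjectured by Kuwagaki [Ku, §16.2]. We prove both, under the two hypotheses below.

### Setting

Let $S$ be a compact connected Riemann surface, $D\subset S$ a finite set (possibly empty), and $S^\circ=S\setminus D$. Let $E$ be a holomorphic bundle of rank $n$ on $S^\circ\times\{|\hbar|<\hbar_0\}$, with a holomorphic $\hbar$-connection, locally $\nabla=\hbar\,d+A(x,\hbar)$.

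Put $u=1/\hbar$ and $\phi=A(\cdot,0)$. Let $\pi:\Sigma\to S^\circ$ be the spectral curve $\det(\lambda-\phi)=0$, with tautological form $\lambda$. The branch values of $\pi$ are the turning points.

**(H1)** $\Sigma$ is smooth (in particular reduced) and connected.

**(H2)** At each point of $D$ there is a root $t=z^{1/r}$ of a local coordinate, and a frame over the punctured $t$-disc, with the following properties. The frame is holomorphic in $(t,\hbar)$, the deck group permutes its vectors, and in it
$$A=\operatorname{diag}(\lambda_1(t),\dots,\lambda_n(t))+\hbar B(t,\hbar).$$
Here the forms $\lambda_i$ are meromorphic, $\lambda_i-\lambda_j$ has a pole of order $k_{ij}\ge1$ for $i\neq j$, and $B$ has at most a simple pole.

Condition (H2) is empty if $D=\emptyset$. It holds for Fuchsian systems whose residues have distinct eigenvalues at $\hbar=0$. It also holds for $P(x,\hbar\partial_x)\psi=0$ when $P(x,y)$ is a polynomial, monic in $y$, whose roots satisfy $|y_i-y_j|\asymp\max_k|y_k|$ at infinity: use the Vandermonde frame of the companion system. This includes the Berk–Nevins–Roberts equation.

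Away from turning points, $E[[\hbar]]$ splits uniquely into $\nabla$-invariant lines, one for each sheet. Let $\gamma$ be a path in $\Sigma$ from $q$ to $q'$ whose projection avoids turning points. Projecting onto the line of $q$ and transporting along $\gamma$ gives
$$\hat T_\gamma=e^{-uZ_\gamma}\hat W_\gamma,\qquad Z_\gamma=\int_\gamma\lambda,\qquad \hat W_\gamma=\sum_{k\ge0}W_{\gamma,k}\hbar^k .$$
The $W_{\gamma,k}$ are matrices, once $E_{\pi(q)}$ and $E_{\pi(q')}$ are trivialized holomorphically in $\hbar$. As functions of $q'$, the columns of $\hat T_\gamma$ are the WKB solutions. For closed $\gamma$, its trace is the Voros symbol.

Up to sign, $\hat T_\gamma$ depends only on the endpoints and the homology class of $\gamma$. Indeed, near a point of ramification index $r$, formal block diagonalization splits off a holomorphic block of rank $r$. Its determinant has trivial monodromy, so a small loop around the point has Voros symbol $(-1)^{r-1}$.

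Fix a finite set $M\subset S^\circ$ of non-turning points, and let $I=\pi^{-1}(M)$. Choose $q_0\in I$, paths $\gamma_q$ from $q_0$ to each $q\in I$, and loops $\delta_1,\dots,\delta_b$ at $q_0$ forming a basis of $H_1(\Sigma,\mathbb Z)$. Let $\Gamma$ be the set of paths
$$\beta=(q',\kappa,q):=\gamma_{q'}\,\delta^{\kappa}\,\gamma_q^{-1},\qquad \kappa\in\mathbb Z^b .$$
Write $\beta\sim\gamma$ if their initial points have the same projection to $M$, and likewise their final points. Put $\|\beta-\gamma\|=|\kappa(\beta)-\kappa(\gamma)|$. Given $c>0$, define
$$\Gamma_\gamma=\{\beta\sim\gamma:\ |Z_\beta-Z_\gamma|\ge c(1+\|\beta-\gamma\|)\},\qquad \Omega_\gamma=\{Z_\beta-Z_\gamma:\beta\in\Gamma_\gamma\}.$$
Only $O(L^b)$ elements of $\Gamma_\gamma$ have $|Z_\beta-Z_\gamma|\le L$. Let $\Theta$ be the countable set of arguments of the points of all the $\Omega_\gamma$. Put $\ell_\theta(u)=\operatorname{Re}(e^{i\theta}u)$ and
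$$\varphi_\gamma(\xi)=\sum_{k\ge0}W_{\gamma,k}\frac{\xi^{k+1}}{(k+1)!}.$$
Thus $\varphi_\gamma$ is the Borel transform of $\hbar^2\hat W_\gamma$, and $\varphi_\gamma''$ is that of $\hat W_\gamma-W_{\gamma,0}$.

### Results

**Theorem.** *Assume (H1) and (H2). There are $c,R>0$ such that the following holds for every $\gamma\in\Gamma$.*

**(a) Summability.** *The series $\varphi_\gamma$ converges and extends holomorphically to the star*
$$\mathbb E_\gamma=\mathbb C\setminus\bigcup_{\omega\in\Omega_\gamma}[1,\infty)\,\omega,$$
*where $|\varphi_\gamma(\xi)|\le C_\gamma e^{R|\xi|}$. Hence for every $\theta\notin\Theta$ the Borel sum*
$$W^\theta_\gamma(u)=u^2\int_0^{e^{i\theta}\infty}e^{-u\xi}\varphi_\gamma(\xi)\,d\xi$$
*exists for $\ell_\theta(u)>R$. For $\theta$ outside a set of Hausdorff dimension zero, $\varphi_\gamma''$ also grows at most exponentially along the ray.*

**(b) Resurgence.** *For each $L$ there is a finite subset of $\{Z_\beta-Z_\gamma:\beta\sim\gamma\}$ such that $\varphi_\gamma$ continues along every path of length $<L$ that avoids this subset after leaving $0$. Every branch is a finite linear combination of the functions $\varphi_\beta(\xi-Z_\beta+Z_\gamma)$. Every singularity $\omega$ has the form $g_1(\xi)\log(\xi-\omega)+g_2(\xi)$ with $g_1,g_2$ holomorphic.*

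**(c) Stokes and connection formulas.** *Put $T^\theta_\beta=e^{-uZ_\beta}W_\beta^\theta$. For $\theta,\theta'\notin\Theta$ with $|\theta-\theta'|\le\pi/2$,*
$$T_\gamma^{\theta'}=T^\theta_\gamma+\sum_{\beta\in\Gamma_\gamma}n_{\gamma\beta}\,T^\theta_\beta\qquad(\ell_\theta,\ell_{\theta'}>R),\tag{1}$$
*where only $\beta$ with $\arg(Z_\beta-Z_\gamma)$ between $\theta$ and $\theta'$ occur. The exact parallel transport along any path $\wp\subset S^\circ$ between points of $M$ is*
$$T(\wp)=\sum_{\beta}n_\beta(\wp,\theta)\,T^\theta_\beta\qquad(\ell_\theta>R).\tag{2}$$
*Both sums converge absolutely, and their coefficients do not depend on $\hbar$.*

**Corollary.** *Let $G$ be holomorphic near the leading terms of $\hat W_{\gamma_1},\dots,\hat W_{\gamma_k}$. Then $G(\hat W_{\gamma_1},\dots,\hat W_{\gamma_k})$ satisfies (a), with singular set $\bigcup_i\Omega_{\gamma_i}$ and a suitable $R$. Its Borel transform is endlessly continuable.*

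This covers scalar WKB solutions normalized at a base point, since they are ratios of matrix entries. Even in rank two, (a) includes directions with divergent trajectories.

I do not identify the constants in (c) with BPS indices, nor the actual singularities with the trees of a spectral network. Singular spectral curves are not covered. Neither are poles violating (H2), such as those of the massless $T_3$ equation.

### Method

For level-one systems, Loday-Richaud and Remy [LR] show that the Borel singularities are equivalent to the Stokes cocycle graded by the exponential torus. Their estimates use Écalle's method of perturbation and majorant series. We construct a similar graded cocycle first, factor it, and read off the Borel plane from it.

There is no differential equation in $\hbar$ to supply the cocycle. Instead we use all connections near the Hitchin fibre of $\phi$. Because this fibre is compact, their approximate Voros symbols fill a rotation-invariant domain in $(\mathbb C^*)^b$. Stokes transitions therefore have Laurent expansions, as Écalle–Voronin horn maps do. These expansions give the grading, and Cauchy's inequalities bound their support.

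The outcome has the form of the analytic wall-crossing structures of Kontsevich and Soibelman [KS], who conjectured that such structures underlie resurgence. Section 3 is related to Arinkin's formal abelianization [Ar].

Below, $c,\epsilon$ are small constants and $C,R$ are large ones. They may change from line to line. *Negligible* means $O(e^{-c|u|})$.

## 2. WKB data up to negligible errors

Consider a holomorphic family of $\hbar$-connections on a disc without turning points, with parameters in a compact set. In an eigenframe $(\mathbf b_i)$ of $A$ we have $\nabla=\hbar d+(\Lambda+\hbar B)dx$, with $\Lambda$ diagonal.

Let $f$ have zero $i$-th component. The line spanned by $\mathbf b_i+f$ is invariant if and only if
$$f=\mathcal Rf:=-\hbar(\Lambda-\Lambda_{ii})^{-1}\big(f'+N(f)\big),$$
where $N$ is a quadratic polynomial with bounded coefficients.

**Lemma 1.** *On a smaller disc there is $f=O(\hbar)$ with $f-\mathcal Rf$ negligible. It is holomorphic in the parameters for fixed $\hbar$, and asymptotic to the formal solution. Any $g=O(\hbar)$ with $g-\mathcal Rg$ negligible differs negligibly from $f$ on a still smaller disc.*

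*Proof.* We use Neishtadt's iteration [Nei]. For $|f|,|g|\le1$, Cauchy's estimate gives
$$\|\mathcal Rf-\mathcal Rg\|_{r-s}\le C|\hbar|s^{-1}\|f-g\|_r,$$
where $\|\cdot\|_r$ is the supremum on the disc of radius $r$. With $s=2C|\hbar|$, each step contracts by $1/2$.

Take $f=\mathcal R^{k_0}0$ with $k_0=\lfloor c|u|\rfloor$. Then $f=O(\hbar)$ and $|f-\mathcal Rf|\le2^{-k_0}$. The same iteration gives $|g-f|\le2\sup|g-\mathcal Rg|+2^{-k_0}$. Finally, $k$ steps with fixed $s$ give $f-\mathcal R^k0=O(\hbar^k)$ for each fixed $k$. ∎

Cut a path $\gamma$ into finitely many arcs lying in such discs. On each arc, project onto the relevant almost invariant line along the others, and transport by the induced connection. This defines $T_\gamma$, and $e^{uZ_\gamma}T_\gamma\sim\hat W_\gamma$. Put
$$X=(\operatorname{tr}T_{\delta_1},\dots,\operatorname{tr}T_{\delta_b})\in(\mathbb C^*)^b,\qquad v_q=T_{\gamma_q}v_{q_0},$$
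where $v_{q_0}$ spans the line at $q_0$. Then $v=(v_q)$ is a frame of $\bigoplus_{x\in M}E_x$, defined up to a common scalar. The uniqueness in Lemma 1 gives the following.

> **(Inv)** Suppose two such connections have $u-u'=O(1)$. Suppose the flat connections $\hbar^{-1}\nabla$ are related by an isomorphism which, with its inverse, is bounded near the chosen paths. Then their data $X$ and $v$ agree up to negligible relative errors.

## 3. Connections near a Hitchin fibre

### The moduli space

Near $D$, all frames and matrices are taken equivariant for the permutation action in (H2). Let $\bar\Sigma$ be the smooth compactification of $\Sigma$, and $\tilde D=\bar\Sigma\setminus\Sigma$. Equivariant diagonal matrices are the same as functions on $\bar\Sigma$ near $\tilde D$. Let $\zeta$ be the diagonal matrix given by local coordinates at $\tilde D$ that are monomials in $t$.

Let $Q$ be the diagonal polynomial in $1/t$, without constant term, such that $\operatorname{diag}(\lambda_i)-dQ$ has at most a simple pole. Let $\mathcal G$ be the set of holomorphic matrices with $g_{ij}=O(t^{k_{ij}})$ for $i\ne j$. It is an algebra, since $k_{ij}\le\max(k_{il},k_{lj})$.

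An *object* consists of a number $\hbar$, a bundle with $\hbar$-connection on $S^\circ$, and at each point of $D$ a $\mathcal G^\times$-orbit of frames in which
$$A=dQ+m\,d\log\zeta+\text{holomorphic},\qquad m\in\mathbb C^{\tilde D}.\tag{3}$$
The group $\mathcal G^\times$ preserves this shape and the residues $m$. We only consider small $\hbar$, and $m$ close to the residues of $\lambda$.

**Lemma 2.** *The given connection defines a holomorphic family of objects. For each $k$, objects with small enough $\hbar$ have frames (3) in which the off-diagonal part of $A$ is $O(t^k)\,dt/t$. These frames can be chosen holomorphically in local families, and any two differ by a matrix that is diagonal modulo $t^k$.*

*Proof.* In (H2), group the indices into blocks on which $Q_i=Q_j$. The diagonal blocks of the residue of $A-dQ$ have distinct eigenvalues. Diagonalize them by a matrix $1+O(\hbar)$, constant in $t$ and commuting with $Q$.

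Now suppose the off-diagonal part of $A$ is $O(t^s)\,dt/t$, with $s\ge0$. Apply the gauge transformation $1+g$, where $g$ is off-diagonal and
$$g_{ij}=-A_{ij}/(A_{ii}-A_{jj}+s\hbar\,dt/t).$$
Then $g=O(t)$, and the off-diagonal part becomes $O(t^{s+1})\,dt/t$. The step $s=0$ produces (3). For $s\ge1$ we have $g\in\mathcal G$.

If $g$ relates two of the resulting frames, then $(A_{ii}-A'_{jj})g_{ij}+\hbar\,dg_{ij}=O(t^k)\,dt/t$. For small $\hbar$ and $i\ne j$, this forces $g_{ij}=O(t^k)$. ∎

**Lemma 3.** *There is a complex manifold $\mathcal H$ of isomorphism classes of objects, with a submersion $\hbar:\mathcal H\to\mathbb C$, such that:*

1. *The objects have only scalar automorphisms, and $\mathcal H$ locally carries a universal family.*
2. *The fibre $\mathcal H_0$ maps properly and submersively onto a ball $\mathcal B\ni0$ of smooth spectral curves $\Sigma_a$, with $\Sigma_0=\Sigma$. The fibre $J_a$ is a component of $\operatorname{Pic}\bar\Sigma_a$.*
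3. *Variation of $\lambda$ identifies $T_a\mathcal B$ with $F_a=H^0(\bar\Sigma_a,K(\tilde D))$.*
4. *The given connection is a holomorphic arc in $\mathcal H$ through a point of $J_0$.*

*Proof.* We use standard deformation theory. Bundles with orbits of frames are torsors under a smooth affine group scheme on $S$, so they form a smooth algebraic stack [He, Prop. 1]. Objects form a stack of finite type over it.

Let $\mathcal G_E$ be the sheaf of endomorphisms that lie in $\mathcal G$ at $D$. Let $\mathcal A_E$ be the sheaf of endomorphism-valued forms whose polar part at $D$ is diagonal and simple. By the Čech computation of [BR], infinitesimal automorphisms, deformations and obstructions relative to $\hbar$ lie in the hypercohomology groups $\mathbb H^0,\mathbb H^1,\mathbb H^2$ of $\nabla:\mathcal G_E\to\mathcal A_E$. Near an unobstructed object with $\mathbb H^0=\mathbb C$, isomorphism classes therefore form a manifold, submersive over $\hbar$ and satisfying item 1.

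Take $\hbar=0$. The differential of the complex is $\operatorname{ad}\phi$. On $S^\circ$, $\phi$ is regular because the spectral curve is smooth. At $D$, it is diagonalized by an element of $\mathcal G^\times$: divide the eigenvector equations by $\lambda_i-\lambda_j$ and apply the implicit function theorem. Hence
$$\ker\operatorname{ad}\phi=\pi_*\mathcal O_{\bar\Sigma},\qquad \operatorname{coker}\operatorname{ad}\phi=\pi_*K_{\bar\Sigma}(\tilde D).$$
Thus $\mathbb H^0=\mathbb C$ and $\mathbb H^2=H^1(K_{\bar\Sigma}(\tilde D))$, and there is an exact sequence
$$0\to H^1(\mathcal O_{\bar\Sigma})\to\mathbb H^1\to H^0(K_{\bar\Sigma}(\tilde D))\to0.\tag{4}$$

If $D\neq\emptyset$, then $\mathbb H^2=0$. If $D=\emptyset$, the trace is an isomorphism on $\mathbb H^2$. The obstruction is then that of the determinant, an $\hbar$-connection on a line bundle of degree zero, so it vanishes.

The last map in (4) is the variation of $\lambda$. So the characteristic polynomial has constant rank. By the spectral correspondence $L\mapsto\pi_*L$ [BNR] and the diagonalization at $D$, its fibres are the Picard varieties. The component $J_0$ is compact, so items 2 and 3 hold near it.

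It remains to check that $J_0$ has a Hausdorff neighbourhood. If two points of $J_0$ could not be separated, semicontinuity would give a nonzero morphism between them. This is a nonzero map between line bundles of equal degree on $\bar\Sigma$, hence an isomorphism. Compactness of $J_0$ now gives the neighbourhood. ∎

### Symmetries

Let $\mathsf N=\{\nu\in\mathbb Z^{\tilde D}:\sum\nu_q=0\}$. The next lemma combines isomonodromic deformation with Schlesinger transformations.

**Lemma 4.** *The group $\mathbb C\times\mathsf N$ acts holomorphically on the germ of $\mathcal H$ along $\mathcal H_0$, preserving each $J_a$. The element $(s,\nu)$ sends $u$ to $u+s$ and $um$ to $um+\nu$.*

*Locally on $\mathcal H$, including at $\hbar=0$, the action lifts to holomorphic isomorphisms of the bundles on $S^\circ$. These intertwine the connections $\hbar^{-1}\nabla$ and compose correctly up to scalars.*

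*Proof.* Take a frame $\mathbf b$ from Lemma 2 with $k$ large. Let $\nu$ replace $\mathbf b$ by $\mathbf b\zeta^\nu$, changing nothing on $S^\circ$. This preserves (3) and adds $\hbar\nu$ to $m$.

Next, over $\mathbb C[\varepsilon]/\varepsilon^2$, replace $(\hbar,\nabla,\mathbf b)$ by
$$\big((1-\varepsilon\hbar)\hbar,\ (1-\varepsilon\hbar)\nabla,\ \mathbf b(1+\varepsilon Q)\big).$$
The new matrix is $A+\varepsilon\big([A,Q]-\hbar(A-dQ)\big)$. It has shape (3), with residues $(1-\varepsilon\hbar)m$. By universality, this defines a holomorphic vector field $V$ on $\mathcal H$ with $Vu=1$ and $V(um)=0$.

On $S^\circ$, the pair $(E,\hbar^{-1}\nabla)$ has not changed. So $V$ lifts holomorphically to the universal bundle on $S^\circ$, preserving $\hbar^{-1}\nabla$. Let $s$ act by the flow of $V$.

By Lemma 2, neither operation depends on $\mathbf b$. They commute because $Q$ and $\zeta$ are diagonal. At $\hbar=0$ they preserve the spectral curve and the degree, and the flow is complete on the compact fibres $J_a$. ∎

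### The limit of the Voros symbols

Use local coordinates $(a',j,\hbar)$ on $\mathcal H$, where $a'$ extends the map $\mathcal H_0\to\mathcal B$. Substitute $a'=a+\hbar\dot a$. This gives a manifold $\tilde{\mathcal H}$ over $\mathcal B\times\mathbb C$, with coordinates $(a,\dot a,j,\hbar)$.

For $\hbar\ne0$, its fibre $\tilde{\mathcal H}_{a,\hbar}$ is $\mathcal H_\hbar$. The fibre $\tilde{\mathcal H}_{a,0}$ is an $F_a$-torsor over $J_a$. The action of Lemma 4 extends to $\tilde{\mathcal H}$, because it preserves each $J_a$.

Let $Z(a)\in\mathbb C^b$ be the vector of periods of $\lambda$ on $\Sigma_a$, and put $Y=e^{uZ(a)}X$.

**Lemma 5.** *Locally uniformly on $\tilde{\mathcal H}$, we have $Y=Y_0+O(\hbar)$. The map $Y_0:\tilde{\mathcal H}_{a,0}\to(\mathbb C^*)^b$ is a holomorphic Galois covering with deck group $\mathsf N$.*

*Proof.* At fixed $(a',j)$, write $A=\phi+\hbar A_1+\cdots$. Let $\nabla^1$ be the connection obtained by projecting $d+A_1$ onto the eigenline. We identify this line with the spectral line bundle $L$ through the evaluation map $\pi^*\pi_*L\to L$. By Section 2, $Y=Y_0+O(\hbar)$, where $Y_0$ is the holonomy of $\nabla^1+\dot a$.

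At $\tilde D$ this connection has simple poles, with residues $\lim u(m-m(a))$.

At a ramification point $x=y^r$, use the basis $1,y,\dots,y^{r-1}$ of $\pi_*L$. The eigenvector is $r^{-1}(1,y^{-1},\dots,y^{1-r})^{\mathsf T}$, and evaluation is the row $(1,y,\dots,y^{r-1})$. Since $A_1=O(y^{r-1})\,dy$, the connection has a simple pole with residue $(1-r)/2$.

We have thus mapped $\tilde{\mathcal H}_{a,0}$ to the space of logarithmic connections on bundles $L\in J_a$, with these fixed residues at ramification points and free residues at $\tilde D$. Such a connection is determined by its holonomy and residues, so the map does not depend on coordinates. It is a morphism of $F_a$-torsors over $J_a$, hence an isomorphism.

The target is a torsor under the group of degree-zero line bundles with a connection logarithmic at $\tilde D$. By the rank-one Riemann–Hilbert correspondence, holonomy maps that group onto $(\mathbb C^*)^b$ with kernel $\mathsf N$. This kernel acts as in Lemma 4. ∎

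## 4. The quotient is almost a tube

Write $Z=Z(0)$ and $Z_q=Z_{\gamma_q}$, and put
$$\eta=\log|X|+\operatorname{Re}(uZ)\in\mathbb R^b .$$
Introduce auxiliary variables $w\in(\mathbb C^*)^2$, and set $u=\log|w_1|+i\log|w_2|$. For an open set $\mathcal C\subset\mathbb C\times\mathbb R^b$, define the Reinhardt domain
$$\mathbb T(\mathcal C)=\{(X,w):(u,\eta)\in\mathcal C\}.$$
*Invariant* will mean invariant under the rotations of $w_1$ and $w_2$.

We measure $I\times I$ matrices by the submultiplicative norm
$$|G|_u=\sum_{q,q'}|G_{q'q}|\,\big|e^{-u(Z_{q'}-Z_q)}\big|.$$
For $\beta=(q',\kappa,q)$, let $X^\beta$ be $X^\kappa$ times the matrix unit $E_{q'q}$. Then
$$|X^\beta|_u=\exp\big(-\operatorname{Re}(uZ_\beta)+\kappa\cdot\eta\big).\tag{5}$$
The same formula holds for a scalar monomial $X^\kappa$, with $Z_\beta=\kappa\cdot Z$.

**Proposition 6.** *The smooth manifold $\mathbb T(\{|u|>R,\ |\eta|<\epsilon|u|\})$ has an invariant complex structure, denoted $\mathcal N$. It carries an invariant holomorphic bundle $\mathcal E=\bigoplus_{x\in M}\mathcal E_x$, with an invariant smooth frame $v_q\in\mathcal E_{\pi(q)}$, such that:*

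1. *The map $w$ is holomorphic. On balls of fixed radius, $\log X$ and $v$ differ negligibly from holomorphic coordinates and frames, together with their derivatives of each order. Frames are compared in $|\cdot|_u$.*
2. *Exact parallel transport along a path $\wp$ is an invariant holomorphic section of $\operatorname{End}\mathcal E$.*
3. *For large $|u|$, the given connection defines a point $\mathbf n(u)\in\mathcal N$ over $u$, unique up to rotation. At this point $X$ and $v$ are those of Section 2 up to negligible errors, so $\eta=O(1)$. Invariant holomorphic functions and sections of $\operatorname{End}\mathcal E$, evaluated at $\mathbf n(u)$, are holomorphic in $u$.*

*Proof. Charts.* Every real cohomology class on $\Sigma$ is the real part of a form in $F_0$. By the implicit function theorem, for $|\eta|<\epsilon|u|$ there is a smooth solution $a(u,\eta)\in\mathcal B$ of
$$\operatorname{Re}\big(u(Z(a)-Z)\big)=-\eta$$
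that is homogeneous of degree zero and vanishes at $\eta=0$. It is $O(|\eta|/|u|)$, and its derivative is $O(1/|u|)$.

For a point $p=(X_p,u_p)$, let $a_p$ be the corresponding value. Then $Y_p=e^{u_pZ(a_p)}X_p$ lies in the compact torus $|Y|=1$. By Lemma 5, it has a preimage under $Y_0$ in a fixed compact subset of $\tilde{\mathcal H}$.

Near this preimage, the inverse function theorem gives a holomorphic inverse of $X$,
$$\Psi_p:B_p\to\tilde{\mathcal H}_{a_p,1/u_p}.$$
Here $B_p$ is a ball about $X_p$, of fixed small radius $\rho$ in logarithmic coordinates. We take $\rho$ so small that $um$ varies by less than $1/10$ on each image. These charts have the following property.

> If $h\in\tilde{\mathcal H}_{a_p,1/u_p}$ stays in a compact subset of $\tilde{\mathcal H}$, if $X(h)\in\frac12B_p$, and if $|u_p|$ is large, then $\nu h\in\Psi_p(B_p)$ for some bounded $\nu\in\mathsf N$.

To see this, take a sequence with $\hbar\to0$ and pass to a convergent subsequence. By Lemma 5, a deck transformation moves the limit of $h$ into the interior of the limiting chart. The same transformation then works for small $\hbar$.

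*Transitions.* Suppose $p$ and $p'$ are within $\rho/10$ of each other. Then $a_p-a_{p'}=O(\hbar)$, so the property above defines
$$\tau_{p'p}=\Psi_{p'}^{-1}\circ(u_{p'}-u_p,\nu_{p'p})\circ\Psi_p\quad\text{on }\tfrac14B_p.$$
The integer vector $\nu_{p'p}$ is within $1/5$ of the difference between the values of $um$ at the two centres. It is therefore constant on $\frac14B_p$, and additive for triples of points. Hence the $\tau_{p'p}$ form an exact cocycle. By Lemma 4 and (Inv), they differ negligibly from the identity.

The lifts in Lemma 4 relate the frames $v$ of two charts by block diagonal matrices $G_{p'p}$, defined up to scalars. By (Inv), after rescaling, $G_{p'p}-1$ is negligible in the norm formed with the periods $Z_q(a_p)$. Replacing these by $Z_q$ costs a factor $e^{C\epsilon|u|}$, which is harmless after decreasing $\epsilon$.

Normalize $G_{p'p}$ to have determinant $1$ and to be close to $1$. These matrices then form an exact cocycle too.

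*Gluing.* Choose a net of points $p'$ and a partition of unity $\chi_{p'}(X,u)$ with bounded overlaps and bounded derivatives, with $\chi_{p'}$ supported within $\rho/50$ of $p'$. Within $\rho/20$ of $p$, define $\iota_p(X,w)=(X',w)$. Here $\log X'$ is the weighted mean of the $\log\tau_{p'p}X$, with weights $\chi_{p'}(\tau_{p'p}X,u)$.

Each $\iota_p$ is negligibly close to the identity, with its derivatives, and $\iota_{p'}\circ(\tau_{p'p},\mathrm{id})=\iota_p$. So the maps $\iota_p^{-1}$ form a holomorphic atlas. The $G_{p'p}$ define $\mathcal E$, and averaging the local frames gives $v$. This proves item 1.

Item 2 holds because the lifts intertwine the flat connections.

For item 3, the given arc has $a'=O(\hbar)$, so $\eta=O(1)$. Move it into a nearby chart by an element $(u_p-u,\nu)$. The group law shows that the resulting point does not depend on the chart. Its chart coordinate is holomorphic in $u$, and invariant holomorphic functions are locally independent of $w$. ∎

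## 5. Exact coordinates

An *exact chart* over $\mathcal C$ consists of two things:

- a map $\Phi:\mathbb T(\mathcal C)\to\mathcal N$ of the form $(X,w)\mapsto(Xe^f,w)$, holomorphic for the standard structure on the source;
- a holomorphic frame $v(1+g)$ of $\Phi^*\mathcal E$, with $g$ block diagonal.

We require $f$ and $g$ to be invariant, and call $|f|+|g|_u$ the *error*.

If the error is uniformly small, Cauchy's estimates make $\Phi$ close to the identity in $C^1$ away from the boundary. It is then invertible after a slight shrinking.

Two such charts therefore differ, on their slightly shrunken overlap, by a substitution $X\mapsto Xe^\alpha$ and a change of frame $1+\sigma$. The functions $\alpha$ and $\sigma$ are holomorphic, invariant, and bounded by a constant times the sum of the errors. If the overlap is connected, they are Laurent series in $X$ alone.

**Lemma 7.** *For every $\vartheta$ there is an exact chart with negligible error over*
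$$\{|u|>R,\ |\arg u-\vartheta|<3\pi/8,\ |\eta|<\epsilon|u|\}.$$
*The constants do not depend on $\vartheta$.*

*Proof.* Rotate so that $\vartheta=0$. With $\epsilon$ from Proposition 6, put
$$\varrho=\big(1+|u|^2/16+|\eta|^2/\epsilon^2\big)^{1/2}-\operatorname{Re}u+R,\qquad U=\{\varrho<0\}\subset\mathcal N.$$
Since $\sqrt2/4<\cos(3\pi/8)$, the set $U$ contains a unit neighbourhood of the required tube, once $\epsilon$ is replaced there by $\epsilon/4$ and $R$ is enlarged.

The real Hessian of $\varrho$ in $(u,\eta)$ is at least $c|u|^{-3}$. The complex structure differs negligibly from the standard one. So for large $R$, the form $\varpi=i\partial\bar\partial(|u|^2+|\eta|^2)$ is Kähler with negligible curvature, and $i\partial\bar\partial\varrho\ge c|u|^{-3}\varpi$. The exhaustion $|u|^2+|\eta|^2-\log(-\varrho)$ shows that $U$ is Stein.

We use Hörmander's theorem in the following form [De, VIII.6.1]. Let $\mathcal F$ be a Hermitian holomorphic bundle on $U$ such that $\mathcal F\otimes K_U^{-1}$ has Nakano curvature at least $k\varpi$, with $k$ a positive function. Then every $\bar\partial$-closed $\mathcal F$-valued $(0,1)$-form $\psi$ with $\int|\psi|^2/k<\infty$ equals $\bar\partial f$, for some $f$ with $\int|f|^2\le\int|\psi|^2/k$.

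Apply this in two cases:

- to $\psi=\bar\partial\log X_i$, with the trivial bundle;
- to $\psi=\bar\partial v_q$, with $\mathcal F=\mathcal E_{\pi(q)}$ and the metric in which the $v_{q'}$ are orthogonal of length $|e^{-u(Z_{q'}-Z_q)}|$.

The functions $\operatorname{Re}u$ and $\operatorname{Im}u$ are pluriharmonic. So in both cases $\psi$ and the curvature are negligible.

Multiply the metrics by $e^{c_1(\operatorname{Re}u-\varrho)}$. On $U$, this weight lies between $e^{c_1|u|/4}$ and $e^{2c_1|u|}$. For small $c_1$ and then large $R$, the theorem applies with $k=c|u|^{-3}$. Average the solutions over the rotations of $w$. By interior elliptic estimates, they are negligible with their derivatives at distance at least $1$ from $\partial U$.

Subtracting the solutions from $\log X_i$ and $v_q$ gives holomorphic coordinates and a holomorphic frame. The inverse of the coordinate map is the required chart. ∎

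Borel summation requires a full half-plane. The next step is an analytic factorization, in the spirit of [KS], solved by perturbation and majorant series.

**Lemma 8.** *For every $\theta$ there is an exact chart over the wedge*
$$\mathcal W_\theta=\{\ell_\theta(u)>R,\ |\eta|<\epsilon\,\ell_\theta(u)\}$$
*with error $O(e^{-c\ell_\theta(u)})$. The constants do not depend on $\theta$.*

*Proof.* Rotate so that $\theta=0$. Let $(\Phi_\pm,v_\pm)$ be the charts of Lemma 7 for $\vartheta=\pm\pi/4$. On their overlap,
$$\Phi_-(X)=\Phi_+(Xe^{\alpha(X)}),\qquad v_-=v_+(1+\sigma(X)).$$
Apply Cauchy's inequality and (5), with $\eta$ parallel to $\kappa$. The Laurent coefficients $c_\beta$ of $\alpha$ and $\sigma$ satisfy
$$|c_\beta|\le C\exp\big(\operatorname{Re}(uZ_\beta)-c|u|(1+|\kappa|)\big)\qquad(|\arg u|\le\pi/9,\ |u|\ge R).$$
Letting $|u|\to\infty$ shows that they are supported in
$$\mathfrak S=\{\beta:\operatorname{Re}(e^{\pm i\pi/9}Z_\beta)\ge c(1+|\kappa|)\text{ for both signs}\}.$$
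This set is closed under multiplication of monomials. On it,
$$1+|\kappa|+|Z_\beta|\le C\operatorname{Re}Z_\beta,\qquad |c_\beta|\le Ce^{R\operatorname{Re}Z_\beta}.\tag{6}$$

Series supported in $\mathfrak S$ form a Banach algebra for the norm $\sum|c_\beta|e^{-R_1\operatorname{Re}Z_\beta}$. Let $\Pi_+$ keep the terms with $\operatorname{Im}Z_\beta\le0$, and let $\Pi_-=1-\Pi_+$. Insert a parameter $s$ and solve
$$h_-=-s\,\Pi_-\alpha(Xe^{h_-})$$
in powers of $s$. The solution is majorized in norm by the power series solution of
$$y=s\,\mathsf M(y),\qquad \mathsf M(y)=\sum_\beta|\alpha_\beta|\,e^{-R_1\operatorname{Re}Z_\beta}\,e^{|\kappa|_1y}.$$
By (6), $\mathsf M(1)\le1$ for large $R_1$. The successive approximations to $y$ are then at most $1$ at $s=1$, so both series converge there.

Set $s=1$ and $h_+=\Pi_+\alpha(Xe^{h_-})$. Then $h_-+\alpha(Xe^{h_-})=h_+$.

For large $R_1$, the series $\tilde\sigma=\sigma(Xe^{h_-})$ has norm less than $1/2$. Solve $g_-=-\Pi_-(\tilde\sigma(1+g_-))$ by a Neumann series, and put $g_+=\Pi_+(\tilde\sigma(1+g_-))$. Then $(1+\tilde\sigma)(1+g_-)=1+g_+$.

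Consider the region $\mathcal W_0\cap\{\pm\operatorname{Im}u>-1\}$, with $\epsilon$ small and $R$ large. By (5) and (6), every monomial of $h_\pm$ and $g_\pm$ satisfies there
$$|X^\beta|_u\le\exp\big(-\tfrac12\operatorname{Re}u\cdot\operatorname{Re}Z_\beta\big).$$
So these series converge there and are $O(e^{-c\operatorname{Re}u})$. The charts $\Phi_\pm(Xe^{h_\pm})$, with frames $v_\pm(1+g_\pm)$, agree for $|\operatorname{Im}u|<1$. They glue to the required chart. ∎

## 6. The graded Stokes cocycle

Let $X^\theta$ and $v^\theta$ be the coordinates and frame of Lemma 8. For every $\theta$ and $\beta=(q',\kappa,q)$, evaluate at $\mathbf n(u)$ to define
$$T^\theta_\beta(u)=(X^\theta)^\kappa\,v^\theta_{q'}\otimes(v^\theta_q)^*,\qquad W^\theta_\beta=e^{uZ_\beta}T^\theta_\beta.$$
Section 7 shows that these are the Borel sums.

By Proposition 6 and Lemma 8, $W_\beta^\theta$ is holomorphic for $\ell_\theta\ge R$ and bounded there by $C^{1+|\kappa|}$. It differs from the approximation of Section 2 by $O(e^{-c\ell_\theta})$. In particular, $W^\theta_\beta\sim\hat W_\beta$ as $e^{i\theta}u\to+\infty$.

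Formula (2) is the Laurent expansion of the section $T(\wp)$ on $\mathbb T(\mathcal W_\theta)$, evaluated at $\mathbf n(u)$.

**Lemma 9.** *Formula (1) holds for all $\theta,\theta'$ with $|\theta-\theta'|\le\pi/2$. With $\omega=Z_\beta-Z_\gamma$, we have uniformly in $\theta,\theta'$*
$$|n_{\gamma\beta}|\,\sup|W^\theta_\beta|\le C_\gamma e^{(R-1)|\omega|}.\tag{7}$$

*Proof.* Put $\mu=\min(\ell_\theta,\ell_{\theta'})$. On $\{\mu>R,\ |\eta|<\epsilon\mu\}$, the two charts differ by $\alpha,\sigma=O(e^{-c\mu})$. In the chart $\theta$, the difference $T^{\theta'}_\gamma-T^\theta_\gamma$ is
$$e^{\kappa(\gamma)\cdot\alpha}(1+\sigma)X^\gamma(1+\sigma)^{-1}-X^\gamma=\sum_{\beta\sim\gamma}n_{\gamma\beta}X^\beta .$$
Its norm is at most $C_\gamma e^{-c\mu}|X^\gamma|_u$. Cauchy's inequality and (5) give
$$|n_{\gamma\beta}|\le C_\gamma\exp\big(\operatorname{Re}(u\omega)-c\,\mu(u)(1+\|\beta-\gamma\|)\big),$$
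with $c$ independent of $\gamma$.

Suppose $n_{\gamma\beta}\ne0$. Scaling $u$ to infinity gives
$$\operatorname{Re}(u\omega)\ge c\,\mu(u)(1+\|\beta-\gamma\|)\qquad\text{whenever }\mu(u)>0.$$
So $\omega$ lies in the dual cone, which is the closed sector between $\theta$ and $\theta'$. Taking $u$ on the bisector shows that $\beta\in\Gamma_\gamma$, for a suitable $c$. One fixed $u$ on the bisector gives $|n_{\gamma\beta}|\le C_\gamma e^{C|\omega|}$. Since $\|\beta-\gamma\|\le|\omega|/c$, enlarging $R$ gives (7). ∎

For $\omega$ in that sector, $\operatorname{Re}(u\omega)\ge|\omega|\mu(u)$. So if the sector contains no point of $\Omega_\gamma$ of modulus less than $L$, then
$$|W^{\theta'}_\gamma-W^\theta_\gamma|\le C_{\gamma,L}\,e^{-L\min(\ell_\theta,\ell_{\theta'})}.\tag{8}$$

## 7. The Borel plane

### Proof of (a) and (c)

Put $f_\theta=u^{-2}W^\theta_\gamma$. For $\xi\in e^{i\theta}\mathbb R_{\ge0}$, define
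$$\psi(\xi)=\frac1{2\pi i}\int_{\ell_\theta(u)=R}e^{u\xi}f_\theta(u)\,du.$$
Then $|\psi(\xi)|\le C_\gamma e^{R|\xi|}$, and $f_\theta$ is the Laplace transform of $\psi$ along the ray $\theta$. We show that $\psi$ is holomorphic on $\mathbb E_\gamma$, by an argument of Ramis–Sibuya type.

Take a narrow closed sector containing no point of $\Omega_\gamma$ of modulus less than $L$. Rotate it to $|\arg\xi|\le\delta$. Fix a large real $u_0$, and let $r_\theta^\pm=u_0\pm ie^{-i\theta}\mathbb R_{\ge0}$, oriented outwards. For $\arg\xi=\theta\in[-\delta,\delta]$ and $|\xi|<L\cos\delta$, we claim that
$$2\pi i\,\psi(\xi)=\int_{r^+_{-\delta}}e^{u\xi}f_{-\delta}\,du-\int_{r^-_{\delta}}e^{u\xi}f_{\delta}\,du+\int_{u_0}^{+\infty}e^{u\xi}(f_\delta-f_{-\delta})\,du.\tag{9}$$

The left side is the integral of $e^{u\xi}f_\theta$ over $r^+_\theta-r^-_\theta$. On $r^+_\theta$, write $f_\theta=f_{-\delta}+(f_\theta-f_{-\delta})$. Rotate the contour of the first term to $r^+_{-\delta}$, and that of the second to the real ray.

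Both integrands are $O(|u|^{-2})$ in the regions swept out. For the first, $e^{u\xi}$ is bounded there. For the second, use (8) and the inequality $\ell_{-\delta}\ge\ell_\theta\cos\delta-O(1)$, valid in that region. Treating $r^-_\theta$ symmetrically proves (9).

The right side of (9) does not involve $\theta$. It is holomorphic in the open truncated sector and continuous up to its sides. Hence $\psi$ is holomorphic on $\mathbb E_\gamma\setminus\{0\}$. It is bounded near $0$, so it is holomorphic there too. By Watson's lemma, its Taylor series is $\varphi_\gamma$.

This proves the first assertions of (a). It also identifies the functions of Section 6 with the Borel sums, which proves (c).

For the last assertion of (a), note that $\sum_{\omega\in\Omega_\gamma}e^{-s|\omega|}<\infty$ for every $s>0$. So the set of $\theta$ with $|\theta-\arg\omega|<e^{-|\omega|}$ for infinitely many $\omega$ has Hausdorff dimension zero. For any other $\theta\notin\Theta$, the point $re^{i\theta}$ is at distance at least $c_\theta e^{-r}$ from the cuts. Cauchy's estimate gives $\varphi_\gamma''(re^{i\theta})=O(e^{(R+2)r})$. ∎

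### Proof of (b)

Fix a ray of direction $\theta$, and call its two sides $+$ and $-$, in either order. Take sequences of directions tending to $\theta$ from each side. By Montel's theorem, (7) and a diagonal argument, we may assume that the corresponding functions converge to limits $W^\pm_\beta$ for all $\beta$, and that the constants in (1) converge.

Dominated convergence gives
$$W^+_\gamma=W^-_\gamma+\sum_\beta n_{\gamma\beta}\,e^{-u\omega}W^-_\beta,$$
where now $\beta\in\Gamma_\gamma$ and $\omega=Z_\beta-Z_\gamma$ lies on the ray.

Estimate (8) passes to these limits, so (9) also holds for sectors with the ray as one side. Thus each $\varphi_\beta$ has continuous boundary values $\varphi^\pm_\beta$ on the ray, and these are the inverse Laplace transforms of $u^{-2}W^\pm_\beta$. Therefore, on the ray,
$$\varphi^+_\gamma(\xi)=\varphi^-_\gamma(\xi)+\sum_{|\omega|<|\xi|}n_{\gamma\beta}\,\varphi^-_\beta(\xi-\omega).\tag{10}$$
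The sum is finite. By Morera's theorem, $\varphi_\gamma$ continues across the ray at every point outside $\Omega_\gamma$, and its continuation is the right side of (10).

Define finite sets $\mathcal S_\gamma(L)$ recursively. Put $\mathcal S_\gamma(L)=\emptyset$ for $L\le c$, and otherwise
$$\mathcal S_\gamma(L)=\bigcup_{\beta\in\Gamma_\gamma,\ |\omega|<L}\Big(\omega+\big(\{0\}\cup\mathcal S_\beta(L-c)\big)\Big).$$

**Claim.** Starting at any $\xi_0\in\mathbb E_\gamma$, the function $\varphi_\gamma$ continues along every polygonal path of length less than $L-|\xi_0|$ that avoids $\mathcal S_\gamma(L)$. The result is a finite combination of translates of principal branches, as stated in (b).

We argue by induction on $\lceil L/c\rceil$, for all $\gamma$ at once. For $L\le c$, the path meets no cut. In general it stays in $|\xi|<L$, so it crosses cuts finitely often. Where it runs along a cut, we use the branch from the side on which it arrived.

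At a crossing point $\xi_1$, apply (10). The first term is again the principal branch of $\varphi_\gamma$, and we keep following it. Each other term is a principal branch $\varphi_\beta$, at a point of modulus $|\xi_1|-|\omega|\le|\xi_1|-c$. The remaining length is less than
$$L-|\xi_1|\le(L-c)-|\xi_1-\omega|.$$
So the induction hypothesis applies to that term from just beyond the crossing. This proves the claim.

The bound on the length is strict. Hence the continued germs have radii of convergence bounded below along polygons approximating a given admissible rectifiable path. The claim therefore extends to rectifiable paths.

Finally, let $\omega_0\in\Omega_\gamma$. By (10), the continuations of $\varphi_\gamma$ across the ray just before and just after $\omega_0$ are bounded near $\omega_0$. They differ by
$$g(\xi)=\sum_{Z_\beta-Z_\gamma=\omega_0}n_{\gamma\beta}\,\varphi_\beta(\xi-\omega_0),$$
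which is holomorphic at $\omega_0$. Subtracting $\pm g(\xi)\log(\xi-\omega_0)/2\pi i$ leaves a single-valued function of at most logarithmic growth, which is holomorphic. By the claim, the singularities of all other branches have the same form. ∎

### Proof of the Corollary

For large $R$, the functions $G(W^\theta_{\gamma_1},\dots,W^\theta_{\gamma_k})$ are bounded, have the required asymptotic expansion, and satisfy (8). The proof of (a) used nothing else.

Endless continuability follows from (b) and a theorem of Kamimoto and Sauzin [KaS]. It states that substituting series with endlessly continuable Borel transforms and no constant term into a convergent power series gives a series with endlessly continuable Borel transform. ∎
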